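\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Kato's finiteness conjecture for abelian motives]
{On Kato's finiteness conjecture for abelian motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\fM{\mathfrak M}
\newcommand\fN{\mathfrak N}
\newcommand\fQ{\mathfrak Q}
\newcommand\fS{\mathfrak S}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bQ{\mathbb Q}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\Zb{\overline{\mathbb Z}}
\newcommand\tG{\widetilde G}
\newcommand\dR{\mathrm{dR}}
\newcommand\ad{\mathrm{ad}}
\newcommand\ab{\mathrm{ab}}
\newcommand\Fal{\mathrm{Fal}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
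\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Ver}{Ver}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\begin{abstract}
Kato conjectured that a number field carries only finitely many semistable $\bZ$-motives with given Hodge numbers and bounded height.
We prove this up to isogeny for all motives in the tensor category generated by abelian varieties, with no bound on polarizations or Mumford-Tate groups.
We then show that, for these motives, the full conjecture is equivalent to the Mumford-Tate conjecture.
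\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Faltings' work \cite{Faltings83} on the conjectures of Tate and Shafarevich rests on two facts about the height of an abelian variety: it stays bounded in an isogeny class, and it has the Northcott property.
Kato \cite{Kato1} extended this height to pure motives with integral coefficients.
Koshikawa \cite{Kos} modified the definition by means of Kisin modules, and proved the first fact in every weight.

The second fact became Kato's finiteness conjecture (\cite[4.2]{Kato1}, \cite[Conjecture 10.1]{Kos}).
It predicts that, over a fixed number field, only finitely many semistable $\bZ$-motives have given Hodge numbers and height below a given bound.
In this paper we treat it, for Koshikawa's height, on the whole category of \emph{abelian motives}.
These are the motives generated by abelian varieties and Artin motives, with morphisms given by absolute Hodge cycles.

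\begin{thm}\label{main}
Fix a number field $F$, Hodge numbers $h^{r,w-r}$ with $0\leq r\leq w$, and a real number $c$.
The abelian $\bZ$-motives over $F$ with these Hodge numbers, semistable reduction everywhere, and height at most $c$ lie in finitely many isogeny classes.
\end{thm}

The conjecture asks for isomorphism classes.
We do not prove that in general, but we identify exactly what is missing.

\begin{thm}\label{equivalence}
The following are equivalent.
\begin{enumerate}
\item For all $F$, $h^{r,w-r}$ and $c$, the $\bZ$-motives in Theorem~\ref{main} lie in finitely many isomorphism classes.
\item The Mumford-Tate conjecture holds for all abelian varieties over number fields.
\end{enumerate}
\end{thm}

Known cases of (2) give unconditional cases of (1).
For instance, the full conjecture holds for the second cohomology of K3 surfaces and of hyperk\"ahler varieties with $b_2\geq 4$ (Corollary~\ref{HK}).

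Theorem~\ref{main} is an immediate consequence of the next result.
Its first part shows in particular that heights are bounded below.
Its second part is, for abelian motives and up to isogeny, the Shafarevich conjecture proposed in \cite[Conjecture 10.12]{Kos}.

\begin{thm}\label{two}
Fix $F$ and the Hodge numbers.
\begin{enumerate}
\item There are constants $c_1>0$ and $c_2$ such that every semistable abelian $\bZ$-motive $(M,T)$ over $F$ with these Hodge numbers satisfies
\[
h(M,T)\geq c_1\sum_{v\ \mathrm{bad}}\log Nv-c_2 .
\]
\item For a finite set $\Sigma$ of places, there are only finitely many abelian $\bQ$-motives over $F$ with these Hodge numbers and good reduction outside $\Sigma$.
\end{enumerate}
\end{thm}

Earlier finiteness results for such heights concern one family or one isogeny class.
Koshikawa \cite[Section 6]{Kos} treats the fibers of a fixed family with good degenerations, and Pila-Shankar-Tsimerman \cite{PST} study heights defined by $p$-adic Hodge theory on a fixed Shimura variety.
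Lin \cite{Lin}, following Kisin and Mocz, treats the values of the height on one geometric isogeny class under the adelic Mumford-Tate conjecture.
For K3 surfaces and hyperk\"ahler varieties, statements of Shafarevich type go back to Andr\'e \cite{Andre}; see also She \cite{She}.

Our difficulty is that Hodge numbers do not confine a motive to finitely many families.
Infinitely many $\bQ$-groups occur as Mumford-Tate groups, the lattice need not be adapted to the group, and the associated abelian variety need not come with a model over a field of bounded degree.
So we need a comparison with Faltings heights which loses nothing at the primes where the group is ramified.

The key point is an exact formula (Theorem~\ref{linearity}): for suitable lattices, every linear relation between trace forms of representations of the Mumford-Tate group gives, up to Tate motives, the same relation between heights.
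At a finite place, it comes from reading Koshikawa's lattice as a fiber of a determinant line bundle on the affine Grassmannian.
Arbitrary lattices are then handled by a quantitative form of Koshikawa's boundedness theorem.

Section 2 recalls the height.
Sections 3 and 4 prove the two tools just mentioned.
In Section 5 we attach abelian varieties to a motive in a uniform way, and we prove Theorem~\ref{two} in Section 6.
Section 7 deals with the Mumford-Tate conjecture.

\subsection*{Notation and Conventions}
Number fields are subfields of $\Qb\subset\bC$, and we fix embeddings $\Qb\to\Qb_p$ with $|p|_p=p^{-1}$.
The absolute Galois group of $F$ is $G_F$, the cyclotomic character is $\varepsilon$, and $\Frob_v$ is a geometric Frobenius.
Isomorphisms between determinant lines are considered up to sign.

From now on, ``motive'' means abelian $\bQ$-motive.
Its realizations are $M_B$, $M_p=M_B\otimes\bQ_p$ and $M_\dR$.
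We call $M$ \emph{effective} of weight $w$ if its Hodge types are $(r,w-r)$ with $0\leq r\leq w$.
A $\bZ$-motive is a pair $(M,T)$, where $T\subset M_B$ is a lattice such that every $T_p=T\otimes\bZ_p$ is $G_F$-stable.
As in \cite{Kos}, $M$ has good (resp.\ semistable) reduction at $v\mid p$ if $M_p$ is crystalline (resp.\ semistable) at $v$ and inertia at $v$ acts trivially (resp.\ unipotently) on $M_\ell$ for all $\ell\neq p$.

\section{Abelian Motives and Their Heights}

\subsection{Abelian motives}
We use the following facts from \cite[I, II]{DMOS}.
Motives over $F$ form a semisimple Tannakian category.
Over $\Qb$, the Hodge realization is fully faithful, and the Tannakian group of $M$ is its Mumford-Tate group $\MT(M)$.
Over $F$, the Tannakian group $G(M)$ has identity component $\MT(M)$.
Its component group is the Galois group of the field cut out by the Artin motives generated by $M$, and $G_F$ acts on $M_p$ through $G(M)(\bQ_p)$.
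We say that $M$ is \emph{connected} if $G(M)$ is.

The $p$-adic de Rham comparison respects morphisms of motives \cite{Blasius}.
The representations $M_p$ are semisimple by \cite{Faltings83}.

\begin{lem}\label{connected}
Given $F$, $n$ and a finite set $\Sigma$ of places, there is a finite extension of $F$ over which every motive of rank at most $n$, semistable outside $\Sigma$, becomes connected.
\end{lem}

\begin{proof}
The map $G_F\to\pi_0G(M)$ is unramified at finite places outside $\Sigma$, as unipotent elements lie in the identity component.
Take a stable lattice $T$.
The image under this map of the kernel of $G_F\to\GL(T/15T)$ is both a $3$-group and a $5$-group.
Hence $\#\pi_0G(M)\leq\#\GL_n(\bZ/15\bZ)$, and Hermite's theorem applies.
\end{proof}

\subsection{Kisin modules}
Let $K$ be a finite extension of $\bQ_p$ with residue field $k$, ramification index $e$ and uniformizer $\pi$.
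Put $W=W(k)$ and $\fS=W[[u]]$, and let $E(u)$ be the Eisenstein polynomial of $\pi$.
Let $G_\infty$ be the absolute Galois group of $\bigcup_nK(\pi_n)$, where the $\pi_n$ are compatible $p^n$-th roots of $\pi$.

For a stable lattice $T$ in a semistable representation of $G_K$, let $\fM=\fM(T)$ be its Kisin module \cite{Kisin06}.
We normalize it covariantly, so it is the module attached to $T^\vee$ in \cite[Section 2]{Kos}.
It is a finite free $\fS$-module with an identification $\varphi^*\fM[1/E]=\fM[1/E]$, and it has the following properties.
\begin{itemize}
\item $T\mapsto\fM(T)$ is an additive tensor functor, and the $p$-adic completion of $\fM[1/u]$ is the \'etale $\varphi$-module of $T|_{G_\infty}$.
\item $(\varphi^*\fM/E)[1/p]=(B_\dR\otimes T)^{G_K}$, and its $\Fil^i$ is spanned by the image $\Fil^i(T)$ of $\varphi^*\fM\cap E^i\fM$.
\item If this filtration jumps only in $[0,w]$, then $E^w\fM\subset\varphi^*\fM\subset\fM$.
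\end{itemize}
In the last case we put $Q(T)=\fM/\varphi^*\fM$.

\begin{lem}\label{cokernel}
Filter $Q(T)$ by the kernels of the $E^i$.
Multiplication by $E^i$ identifies the $i$-th graded piece with $\Fil^i(T)$, for $i\geq1$.
In particular, $Q(T)$ is finite free over $\bZ_p$.
\end{lem}

\begin{proof}
The kernel of $E^i$ is $(\fM\cap E^{-i}\varphi^*\fM)/\varphi^*\fM$.
On it, the map $x\mapsto E^ix \bmod E\varphi^*\fM$ has image $\Fil^i(T)$, and its kernel is the kernel of $E^{i-1}$.
\end{proof}

\subsection{The height}
Let $(M,T)$ be a semistable $\bZ$-motive over $F$, effective of weight $w$ and rank $n$. Put
\[
L(M)=\bigotimes_{i\geq1}\det\Fil^iM_\dR=\bigotimes_r(\det\gr^rM_\dR)^{\otimes r}.
\]
Let $s\in L(M)$ be nonzero and $\sigma\in\Hom(F,\Qb)$.
The Hodge decomposition for $\sigma$ identifies $s\otimes\bar s$ with $z$ times a generator of the $w$-th power of the determinant of the Betti lattice.
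We put $|s|_{\sigma,\infty}=|z|^{1/2}$.
If $\sigma$ induces the place $v$ above $p$, let $|\cdot|_{\sigma,p}$ be the norm on $L(M)\otimes_\sigma\Qb_p$ defined by the lattice $L_v(T)=\bigotimes_{i\geq 1}\det\Fil^i(T_p)$, with $K=F_v$.
Then
\[
h(M,T)=-\frac1{[F:\bQ]}\sum_\sigma\sum_{p\leq\infty}\log|s|_{\sigma,p}.
\]
This is the height of \cite[Definition 4.4, Remark 4.5]{Kos}, except that we have dropped the additive constant $\frac{nw^2}{4}\log2\pi$.
It is additive in direct sums, and invariant under finite extensions of $F$ \cite[Proposition 4.8]{Kos}.
For an abelian variety $A$, the height of $H^1(A,\bZ)$ differs from the stable Faltings height $h_\Fal(A)$ by an amount bounded in terms of $\dim A$ \cite[Proposition 4.11]{Kos}.

Let $T'\subset T$ be a stable sublattice of $p$-power index.
For $v\mid p$, put $\fQ_v=\fM(T_p)/\fM(T'_p)$.
By Lemma~\ref{cokernel}, the index of $L_v(T')$ in $L_v(T)$ is the index of $Q(T'_p)$ in $Q(T_p)$.
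This gives the formula of \cite[Proposition 8.1]{Kos}:
\begin{equation}\label{isogeny}
h(M,T)-h(M,T')=\frac{\sum_{v\mid p}\log\#(\fQ_v/\varphi^*\fQ_v)}{[F:\bQ]}-\frac w2\log[T:T'].
\end{equation}

\section{Heights in an Isogeny Class}
We need to know how the bound in \cite[Theorem 9.8]{Kos} depends on the auxiliary primes.
The argument below is that of Raynaud \cite{Raynaud} and Koshikawa \cite[Sections 7--9]{Kos}, arranged so as to display this dependence.

\subsection{Characters}

\begin{lem}\label{characters}
Let $\chi\colon G_K\to(\bZ/p^m\bZ)^\times$ be a character whose restriction to $G_\infty$ comes from a free $\fS/p^m$-module of rank one, with Frobenius given by an element $f$ dividing $E^N$.
Put $\delta=\dim_{\bF_p}\fS/(p,f)$ and $m'=\max(1,\lfloor m/2^N\rfloor)$.
Let $\Ver\colon G_{\bQ_p}^\ab\to G_K^\ab$ be the transfer.
Then, on inertia and modulo $p^{m'}$, the character $(\chi\circ\Ver)\,\varepsilon^\delta$ has order dividing $\#\mu_{p^\infty}(K)$.
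\end{lem}

\begin{proof}
Suppose first that $m<2^N$.
Modulo $p$, $f$ is $u^t$ times a unit.
So $\chi\equiv\theta^{-t}$ on inertia, where $\theta$ is the fundamental character of level one.
By local class field theory, $\theta\circ\Ver\equiv\varepsilon^{[k:\bF_p]}$ on inertia, and $\delta=t[k:\bF_p]$.

Suppose $m\geq 2^N$, and write $fg=E^N$.
If $N>0$, then $fg$ vanishes in $O_K/p^m$, so $f$ or $g$ is divisible by $E$ modulo $p^{\lfloor m/2\rfloor}$.
We can cancel $E$, which is a nonzerodivisor.
After $N$ steps, $f$ is $E^t$ times a unit modulo $p^{m'}$, and $\delta=t[K:\bQ_p]$.
Thus $\psi=\chi\varepsilon^t\bmod p^{m'}$ is unramified on $G_\infty$.
As $\varepsilon\circ\Ver=\varepsilon^{[K:\bQ_p]}$, it remains to bound the order of $\psi$ on inertia.

After an unramified twist, $\psi$ cuts out an abelian extension $K'\subset K(\pi_n)$ of $K$, say of degree $p^j$.
The norm $y$ of $\pi_n$ to $K'$ is a uniformizer of $K'$, and its conjugates lie in $\mu_{p^n}y$.
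Let $\tau\in G_K$ act on $\mu_{p^n}$ by the $c$-th power.
Since $K'/K$ is abelian, $\tau(y)/y^c$ is fixed by $G_K$.
Its valuation shows that $c\equiv1\bmod p^j$.
Hence $\mu_{p^j}\subset K$.
\end{proof}

\subsection{A logarithmic bound}

\begin{defn}
Let $a,b$ be positive integers and $M$ a motive of weight $w$.
A place $\lambda\mid\ell$ is \emph{$(a,b)$-pure} for $M$ if there is a $G_\bQ$-stable set $\Omega_\lambda$ of at most $b$ algebraic numbers such that:
\begin{itemize}
\item its elements are integral away from $\ell$, have absolute value $N\lambda^{aw/2}$, and have logarithmic Weil height at most $b\log\ell$;
\item for every $p\neq\ell$, $M_p$ is unramified at $\lambda$, and the eigenvalues of $\Frob_\lambda^a$ lie in $\Omega_\lambda$.
\end{itemize}
\end{defn}

\begin{prop}\label{bounded}
Let $M$ be a semistable motive over $F$, effective of weight $w$ and rank $n$.
Suppose that all places above two distinct primes $\ell,\ell'$ are $(a,b)$-pure.
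Then any two stable lattices satisfy
\[
|h(M,T)-h(M,T')|\leq C\log(\ell\ell'),
\]
where $C$ depends only on $n,w,a,b$ and $d=[F:\bQ]$.
\end{prop}

\begin{proof}
Implied constants depend only on $n,w,a,b,d$.
Put $a_0=(2d)!$, which is divisible by $\#\mu_{p^\infty}(F_v)$ whenever $v\mid p$.
For $1\leq r\leq n$, let $\Omega^{(r)}$ be the set of products
\[
\prod_{\lambda\mid\ell}(\alpha_{\lambda,1}\cdots\alpha_{\lambda,r})^{e_\lambda a_0},\qquad \alpha_{\lambda,i}\in\Omega_\lambda,
\]
where $e_\lambda$ is the ramification index.
They have absolute value $\ell^{aa_0drw/2}$.
Let $R$ be the product of the numbers $\ell^{aa_0\delta}-\beta$ over all $r$, all $\beta\in\Omega^{(r)}$, and all integers $\delta\in[0,drw]$ other than $drw/2$.
It is a nonzero element of $\bZ[1/\ell]$ of height $O(\log\ell)$.
We claim that
\begin{equation}\label{p-part}
|h(M,T)-h(M,T')|=O(v_p(R)\log p)
\end{equation}
if $T'\subset T$ has $p$-power index and $p\neq\ell$.
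Summing over $p$, and using $\ell'$ for $p=\ell$, then proves the proposition.

Put $T_j=T'+p^jT$ and, for $v\mid p$, $\fQ_{v,j}=\fM(T_{j,p})/\fM(T_{j+1,p})$.
This module is killed by $p$ and has projective dimension at most one over $\fS$.
So it is free over $k[[u]]$, of rank $r_j=\dim T_j/T_{j+1}$.
The $r_j$ do not increase.
Put
\[
\delta_j=\sum_{v\mid p}\dim_{\bF_p}\fQ_{v,j}/\varphi^*\fQ_{v,j}\in[0,dr_jw].
\]
If $r_j=r_{j+1}$, multiplication by $p$ gives $\varphi$-equivariant injections $\fQ_{v,j}\to\fQ_{v,j+1}$ with finite cokernels.
Taking determinants, $\delta_j-\delta_{j+1}$ is $p-1$ times the total $\bF_p$-dimension of these cokernels.
So the chain of the $T_j$ breaks into $O(1)$ intervals on which $(r_j,\delta_j)$ is constant and all these maps are bijective.

It suffices to treat one interval, say of length $m$, with values $(r,\delta)$.
Then $T/T'$ is free of rank $r$ over $\bZ/p^m\bZ$, and each $\fQ_v$ is free of rank $r$ over $\fS/p^m$.
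By \eqref{isogeny},
\[
h(M,T)-h(M,T')=m\,(\delta/d-rw/2)\log p .
\]
We may assume $\delta\neq drw/2$, and must show $m=O(v_p(R))$.

Let $\chi=\det(T/T')$ and $m'=\max(1,\lfloor m/2^{n+nw}\rfloor)$.
An inertia element $g$ away from $p$ is unipotent on $\bigwedge^rT_p$, so $(\chi(g)-1)^{2^n}=0$ and $\chi(g)\equiv1\bmod p^{m'}$.
Above $p$ we apply Lemma~\ref{characters} to $\det\fQ_v$, with $N=rw$.
It follows that the character $((\chi\circ\Ver)\,\varepsilon^\delta)^{a_0}\bmod p^{m'}$ of $G_\bQ$ is unramified at all primes, hence trivial.
Evaluating at $\ell$ gives
\[
\prod_{\lambda\mid\ell}\chi(\Frob_\lambda)^{e_\lambda a_0}\equiv\ell^{a_0\delta}\mod p^{m'}.
\]
So the characteristic polynomial of $\bigotimes_\lambda\bigwedge^r\Frob_\lambda^{e_\lambda aa_0}$ on $\bigotimes_\lambda\bigwedge^rT_p$ vanishes at $\ell^{aa_0\delta}$ modulo $p^{m'}$.
It has degree $O(1)$ and its roots lie in $\Omega^{(r)}$.
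Hence $m'=O(v_p(R))$, which proves \eqref{p-part}.
\end{proof}

\section{Heights and Trace Forms}

\subsection{Statement}\label{statement}
Let $G$ be the Tannakian group of a connected semistable motive over $F$.
It is connected and reductive, and we regard its representations as motives.
Let $M_j$ be finitely many representations, effective of weight $w_j$ and rank $n_j$, and fix lattices $T_j\subset M_{j,B}$.
Let $B_j$ be the trace form of $M_j$ on $\Lie G$, and put
\[
d_j=n_jw_j/2=\sum_{i\geq1}\dim\Fil^iM_{j,\dR}.
\]

Fix an integer $\nu\geq1$.
Suppose that for each $p$ we are given:
\begin{itemize}
\item the ring of integers $R_p$ of an extension of $\bQ_p$ of degree $\nu$;
\item a reductive model $\cG_p$ over $R_p$ of $G$, such that $\cG_p(R_p)$ contains the image of $G_F$;
\item $\cG_p$-stable lattices $\Lambda_{j,p}\subset M_{j,B}\otimes R_p$ with $\det\Lambda_{j,p}=\det T_j\otimes R_p$, equal to $T_j\otimes R_p$ for almost all $p$.
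\end{itemize}
A choice of a $\bZ_p$-basis of each $R_p$ turns the $\Lambda_{j,p}$ into a stable lattice $\Lambda_j$ in $M_j^{\oplus\nu}$.

\begin{thm}\label{linearity}
If rational numbers $a_j$ satisfy $\sum a_jB_j=0$ and $\sum a_jd_j=0$, then
\[
\sum_ja_j\,h(M_j^{\oplus\nu},\Lambda_j)=0 .
\]
\end{thm}

We may assume that the $a_j$ are even integers.

\subsection{A line attached to a cocharacter}
Let $\omega$ be a fiber functor on the representations of $G$, with a filtration which is split by a cocharacter over an algebraic closure. Put
\[
L(\omega)=\bigotimes_j\bigotimes_r(\det\gr^r\omega(M_j))^{\otimes ra_j}.
\]
Over an algebraically closed field, $\omega$ is isomorphic to the Betti functor filtered by a cocharacter $\mu$ of $G$, whose conjugacy class is well defined.
The isomorphism is unique up to the parabolic subgroup $P_\mu$.
This group acts on the line by a character whose differential, on a maximal torus containing $\mu$, is $\sum a_jB_j(d\mu,\cdot)=0$.
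Therefore $L(\omega)$ is canonically the scalar extension of a line $L_\mu$ over $\Qb$, which depends only on the class of $\mu$.
This construction commutes with the action of $G_\bQ$.

Let $w_G$ be the central cocharacter defining the weight, and put $\mu^*=w_G\mu^{-1}$.
The weight $r$ space of $\mu$ in $M_j$ is the weight $w_j-r$ space of $\mu^*$.
So $L_\mu\otimes L_{\mu^*}$ is the scalar extension of $D=\bigotimes_j(\det M_j)^{\otimes a_jw_j}$.
Now $D$ is the trivial representation, because $\sum a_jB_j(dw_G,\cdot)=0$, and the $T_j$ give it a generator.
We obtain a $G_\bQ$-equivariant pairing
\[
\langle\ ,\ \rangle\colon L_\mu\otimes L_{\mu^*}\to\Qb .
\]

Let $\iota\colon R_p\to\Zb_p$ be an embedding.
Represent the class of $\mu$ by a cocharacter of $\cG_p\otimes_\iota\Zb_p$; it is unique up to $\cG_p(\Zb_p)$.
Its weight spaces in the $\Lambda_{j,p}$ give a lattice in $L_\mu\otimes\Qb_p$.
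We call it the \emph{standard lattice}, and write $\|\cdot\|_\iota$ for its norm.
Our condition on determinants gives
\begin{equation}\label{perfect}
|\langle x,y\rangle|_p=\|x\|_\iota\|y\|_\iota .
\end{equation}

\subsection{The affine Grassmannian}
Determinant line bundles on the affine Grassmannian are governed by trace forms \cite{KNR}, \cite{Faltings03}.
We need the following integral version of this principle.

Let $O\subset\Zb_p$ be the ring of integers of a finite extension of $\bQ_p$ which contains $\iota(R_p)$ and splits $\cG=\cG_p\otimes_\iota O$.
In this subsection we write $\Lambda_j$ for $\Lambda_{j,p}\otimes_\iota O$.
Let $g\in\cG(O((t)))$ satisfy $\Lambda_j[[t]]\subset g\Lambda_j[[t]]$ for all $j$, and put
\[
\cL_g=\bigotimes_j{\det}_O\bigl(g\Lambda_j[[t]]/\Lambda_j[[t]]\bigr)^{\otimes a_j}.
\]
Over $O[1/p]$, $g$ lies in the double coset of some $\mu(t)^{-1}$, and it defines a filtration of type $\mu$.
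Filtering by the kernels of the $t^i$, as in Lemma~\ref{cokernel}, identifies $\cL_g\otimes\Qb_p$ with $L_\mu\otimes\Qb_p$.

\begin{lem}\label{Grassmannian}
$\cL_g$ spans the standard lattice.
\end{lem}

\begin{proof}
Let $X^\circ$ be the orbit of $\mu(t)^{-1}$ under the positive loop group in the affine Grassmannian of $\cG$, and $X$ its closure.
The scheme $X$ is flat and projective over $O$, and $X^\circ$ is smooth.
As $X$ is the image of a Demazure resolution over $O$, its fibers are, as sets, the Schubert varieties of the fibers of $\cG$; see \cite{Faltings03}.
The orbit of a dominant coweight $\lambda$ has dimension $\langle2\rho,\lambda\rangle$.
So $X\setminus X^\circ$ has codimension at least two.

The lines $\cL_g$ are the fibers of a line bundle $\cL$ on $X$.
Over $X^\circ$ the relative position is constant, so the kernels of the $t^i$ are subbundles.
They identify $\cL|_{X^\circ}$ with the pullback of the line bundle on $\cG/P_\mu$ attached to the trivial character of $P_\mu$ considered above.
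Hence a generator of the standard lattice defines a nowhere vanishing section of $\cL$ over $X^\circ$.
This section and its inverse extend to the normalization of $X$.

The generic point of $g$ lies in $X^\circ$, so $g$ is an $O$-point of $X$ and lifts to the normalization.
The value of the section at this lift generates $\cL_g$.
\end{proof}

\subsection{Proof}
Choose nonzero $s_j\in L(M_j)$, and put $s=\bigotimes s_j^{\otimes a_j}$.
For each $\sigma\in\Hom(F,\Qb)$, the Hodge filtration gives a class $\mu_\sigma$, and $s$ gives an element $s_\sigma\in L_{\mu_\sigma}$.
We have $s_{g\sigma}=g(s_\sigma)$ for $g\in G_\bQ$.
Write $|s^\nu|_{\sigma,p}$ for the product of the $|s_j^{\otimes\nu}|_{\sigma,p}^{a_j}$, computed with the lattices $\Lambda_j$.

Let $c$ be complex conjugation.
The Hodge filtration and its conjugate are split by $\mu$ and $\mu^*$, so $\mu_{c\sigma}=\mu_\sigma^*$.
The archimedean norm depends only on $\det\Lambda_j=(\det T_j)^{\otimes\nu}$, and its definition gives
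\[
|s^\nu|_{\sigma,\infty}^2=|\langle s_\sigma,s_{c\sigma}\rangle|^\nu .
\]
Put $x=\prod_\sigma\langle s_\sigma,s_{c\sigma}\rangle$.
This product does not change if we replace $\sigma\mapsto c\sigma$ by any permutation which carries each class $\mu_\sigma$ to $\mu_\sigma^*$.
Since $\mu\mapsto\mu^*$ commutes with $G_\bQ$, it follows that $x\in\bQ^\times$.
By \eqref{perfect}, $\prod_\sigma\|s_\sigma\|_\iota^2=|x|_p$ for each of the $\nu$ embeddings $\iota$.
So the theorem follows from the product formula for $x$, once we prove
\begin{equation}\label{local}
\prod_\sigma|s^\nu|_{\sigma,p}=\prod_\sigma\prod_\iota\|s_\sigma\|_\iota ,
\end{equation}
where $\sigma$ runs through the embeddings inducing a given place $v\mid p$.

Put $K=F_v$, and take $O$ as above, containing all conjugates of $O_K$ and $R_p$.
By Lemma~\ref{cokernel}, $Q_j=Q(\Lambda_{j,p})$ is free of rank $ed_j$ over $W\otimes_{\bZ_p}R_p$, and its graded pieces are free over $O_K$ of total rank $\nu d_j$.
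We compute $\det_{\bZ_p}Q_j$ in these two ways.
Thus, inside $\bigotimes_\sigma (L(M_j)\otimes_\sigma\Qb_p)^{\otimes\nu}$, the lattices
\[
\bigotimes_\sigma L_v(\Lambda_j)\otimes_\sigma O
\qquad\text{and}\qquad
\bigotimes_{\kappa\colon W\to O}\ \bigotimes_\iota\ {\det}_O(Q_j\otimes_{\kappa,\iota}O)
\]
differ by a factor $y^{d_j}$.
Here $y$ is made of the discriminants of $O_K$ and $R_p$, and is independent of $j$.
These factors cancel, because $\sum a_jd_j=0$.
So we may fix $\kappa$ and $\iota$, and work with $Q_j\otimes_{\kappa,\iota}O$.

We next produce torsors, following Kisin \cite[1.3]{Kisin10}.
The ring $\fS\otimes R_p$ is regular of dimension two.
For a representation $\Lambda$ of $\cG_p$ on a finite free $R_p$-module, $\fM(\Lambda)$ is free over $\fS$, hence projective over $\fS\otimes R_p$.
Away from the closed points, $\Lambda\mapsto\fM(\Lambda)$ is exact and compatible with tensor products over $R_p$.
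Indeed, after inverting $p$ this follows from additivity, as exact sequences split, and along $p=0$ it follows from the theory of \'etale $\varphi$-modules.
So the functor defines a $\cG_p$-torsor there \cite{Broshi}.
A torsor under a reductive group extends across closed points of a regular surface \cite[Th\'eor\`eme 6.13]{CTS}.

After base change by $(\kappa,\iota)$, the functors $\varphi^*\fM$ and $\fM$ therefore give $\cG$-torsors $\cP_0$ and $\cP_e$ over $O[[u]]$.
They are identified outside the zeros $\varpi_1,\dots,\varpi_e$ of $\kappa(E)$, which correspond to the embeddings $\sigma_1,\dots,\sigma_e$ extending $\kappa$.
On the punctured spectrum, glue $\cP_e$ near $\varpi_1,\dots,\varpi_i$ to $\cP_0$ elsewhere, and extend the result to a torsor $\cP_i$.
All $\cP_i$ are trivial, by Lang's theorem.
They give chains of free modules $\fN_{j,0}\subset\dots\subset\fN_{j,e}$, with
\[
{\det}_O(Q_j\otimes_{\kappa,\iota}O)=\bigotimes_{i=1}^e{\det}_O(\fN_{j,i}/\fN_{j,i-1}).
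\]

Now apply Lemma~\ref{Grassmannian} to the pair $(\cP_{i-1},\cP_i)$, with $t=u-\varpi_i$.
Lemma~\ref{cokernel} uses the local parameter $E$ instead of $t$.
This changes the identification of the $j$-th determinant by $\kappa(E)'(\varpi_i)$ raised to the power
\[
\sum_{r\geq1}r\dim\Fil^rM_{j,\dR}=\tfrac12\bigl(B_j(d\mu,d\mu)+d_j\bigr),
\]
and these factors cancel too.
So $\bigotimes_j\det(\fN_{j,i}/\fN_{j,i-1})^{\otimes a_j}$ spans the standard lattice for $\mu_{\sigma_i}$.
This proves \eqref{local} and Theorem~\ref{linearity}.
\qed

\section{Abelian Varieties Attached to a Motive}

\subsection{Setting}
Fix $F$, $n$, $w$ and a finite set $\Sigma$ of places.
In this section and the next, $M$ ranges over the motives over $F$ which are effective of weight $w$ and rank $n$, and semistable outside $\Sigma$.
The words ``bounded'' and ``fixed'', and all implied constants, refer to $F,n,w,\Sigma$ only.

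By Lemma~\ref{connected}, all $M$ become connected over a fixed Galois extension $F_0$ of $\bQ$ containing $F(\sqrt{-1})$.
Let $S$ be the Serre torus of the largest CM subfield of $F_0$ \cite[III]{DMOS}.
Recall that $S=\MT(C)$ for a CM abelian variety $C$.
Recall also that the Mumford-Tate group of a polarizable CM Hodge structure is a quotient of $S$ if its Hodge cocharacter is defined over $F_0$.

By Lemma~\ref{connected} again, there is a fixed number field $F_1\supset F_0$ over which $C$ has a model with good reduction everywhere, and all $M\oplus H^1(C)$ are connected.
Let $G$ be the group of this sum, and $\rho_p\colon G_{F_1}\to G(\bQ_p)$ its Galois representation.
Write $\Lie G^\ad=\bigoplus\fg_i$ with $\fg_i$ simple over $\bQ$.
Each $\fg_i$ acts faithfully on $M_B$.

\subsection{Construction}
The following is Deligne's construction \cite[2.3]{Deligne}, carried out so that the center does not depend on $M$.

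\begin{prop}\label{construction}
There are abelian varieties $A_i$ over $\Qb$ of bounded dimension with the following properties.
Put $V_i=H^1(A_i)$ and $\tG=\MT(M\oplus H^1(C)\oplus\bigoplus V_i)$.
Then $\tG\to G^\ad\times S$ is an isogeny, and $\fg_j$ acts nontrivially on $V_i$ exactly when $j=i$.
\end{prop}

\begin{proof}
Choose an abelian variety $B$ over $\Qb$ whose motive generates $M$.
Then $\fg=\fg_i$ is a factor of $\Lie\MT(B)$.
Decompose $\fg\otimes\Qb$ into simple factors $\fg_x$, and let $\mu_x$ be the component in $\fg_x\otimes\bC$ of the Hodge cocharacter.
Not all $\mu_x$ vanish, by the definition of the Mumford-Tate group.

Let $\cS$ be the set of nontrivial irreducible representations of the various $\fg_x$ which occur as tensor factors of irreducible constituents of $H^1(B,\Qb)$.
It is stable under $G_\bQ$, and every $x$ occurs.
If $s\in\cS$ belongs to $x$ and $\mu_x\neq0$, then $\mu_x$ has exactly two eigenvalues on $s$, of the form $-c(s)$ and $1-c(s)$.
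This bounds the highest weight of $s$.
As $G_\bQ$ permutes the $x$ transitively, all members of $\cS$ have bounded dimension.
Since $\fg$ splits over a field of bounded degree, it has a representation $U$ over $\bQ$, of bounded dimension, whose set of constituents is $\cS$.

Put $V=U\otimes\bQ(\sqrt{-1})$.
Then $V\otimes\bC$ is a sum of pieces indexed by $\cS\times\{\pm\}$.
Let $c_i$ act on the piece $(s,\pm)$ by $c(s)$ if $\mu_x\neq0$.
If $\mu_x=0$, let it act by $1$ on $(s,+)$ and by $0$ on $(s,-)$.
The operator $\sum\mu_x+c_i$ has eigenvalues $0$ and $1$, and its sum with its complex conjugate is $1$.
So it defines a Hodge structure of type $(1,0),(0,1)$ on $V$.

The real form $\fg\otimes\bR$ is inner to the compact form.
So complex conjugation acts on $\cS$ by duality, and commutes with $G_\bQ$.
Hence the smallest $\bQ$-torus $Z_i$ whose complexified Lie algebra contains $c_i$ is compact over $\bR$ modulo scalars.
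The Weil operator induces a Cartan involution on $\fg$, so $V$ is polarizable \cite[1.1]{Deligne}.
Thus $V=H^1(A_i)$ for a complex abelian variety $A_i$.

By construction, the derived group of $\MT(A_i\times B)$ acts on $H^1(B)$ with finite kernel.
Spread out $A_i$ over a $\Qb$-variety, and take the product with the constant family $B$.
The geometric generic fiber is Hodge generic, since Hodge cycles are absolute.
So the connected monodromy group lies in this derived group \cite{Andre92}.
It acts trivially on $H^1(B)$, hence it is trivial.
The family is therefore isotrivial, and $A_i$ is defined over $\Qb$.

Finally, $\Lie\tG\subset\Lie G\oplus\bigoplus\Lie Z_i$, so its derived algebra is $\bigoplus\fg_i$.
Over $F_0$, the motive $M$ is connected and its Hodge filtration is defined.
So the class of its Hodge cocharacter is fixed by $G_{F_0}$, and so are the $c_i$.
Hence the Hodge cocharacter of $\tG^\ab$ is defined over $F_0$, and $\tG^\ab$ is a quotient of $S$.
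It also surjects onto $S$, compatibly with the cocharacters, so $\tG^\ab=S$.
\end{proof}

The kernel of $\tG\to G^\ad\times S$ is the center of a semisimple group of bounded dimension, so it is killed by a fixed integer $m$.
The $m$-th power map of the connected center $Z^0$ of $\tG$ therefore factors through a homomorphism $S\to Z^0$.
For $N=M$ or $V_i$, let $N^\flat$ be the representation of $S$ obtained by pulling back $N$.

\begin{lem}\label{weights}
The $N^\flat$ are effective, and belong to a fixed finite set of representations of $S$.
If $\chi$ is a weight of a maximal torus of $\tG$ on $N$, then $m\chi$ is the sum of a bounded number of roots and a character of $S$ occurring in $N^\flat$.
\end{lem}

\begin{proof}
The Hodge index of a character in $N^\flat$ is $m$ times the average of the Hodge indices on the corresponding eigenspace of $Z^0$ in $N$.
So it is nonnegative and bounded.
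A character of $S$ is determined by the Hodge indices of its Galois conjugates, which gives the first assertion.
The second holds because $m\chi$ descends to $G^\ad\times S$ and $N$ has bounded dimension.
\end{proof}

\subsection{Lattices}\label{lattices}
We construct the data of Subsection~\ref{statement} for $\tG$, with a fixed $\nu$, and for the representations
\[
M,\quad M^\flat,\quad V_i,\quad V_i^\flat,\quad\bQ(-1),\quad\bQ(-2).
\]
Choose any lattices $T_j$ in them.
For almost all $p$ they are representations of a reductive model of $\tG$ over $\bZ_p$, and the image of $\rho_p$ in $G^\ad$ is integral for this model.
For these $p$ we simply extend scalars.

For the other $p$ we use a standard argument, cf.~\cite[Lemma 2.4]{Larsen}.
The group splits over an extension of $\bQ_p$ of bounded degree.
The compact group $\rho_p(G_{F_1})$ then fixes the barycenter of a facet of the building.
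The coordinates of this point have bounded denominators, so it becomes hyperspecial over a further extension of bounded degree.
Let $\cG_p$ be the corresponding model of $\tG$, and take $\cG_p$-stable lattices.
After adjoining a root of a uniformizer, of bounded order, we can rescale them to have the required determinants.
We enlarge the coefficient rings so that all have the same fixed degree $\nu$.

The isogeny $\tG\to G^\ad\times S$ extends to a finite morphism of reductive models, and compact subgroups of a split torus are integral. Hence:
\begin{quote}
$(\ast)$ every element of $\tG(\Qb_p)$ lifting an element of $\rho_p(G_{F_1})$ lies in $\cG_p(\Zb_p)$.
\end{quote}
In particular, the lattices in $M^{\oplus\nu}$ and in the representations of $S$ are $G_{F_1}$-stable.
Let $\Lambda$ be the lattice in $M^{\oplus\nu}$.
The lattice in $V_i^{\oplus\nu}$ defines an abelian variety $A_i'$ over $\Qb$, and we choose a polarization on it.
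By Zarhin's trick,
\[
J_i=(A_i'\times A_i'^\vee)^4
\]
has a principal polarization, built from that of $A_i'$ and an integral matrix.
We have $h_\Fal(J_i)=8h_\Fal(A'_i)$ by \cite{Raynaud}.

\subsection{Fields of definition}
We cannot bound the degree of a field of definition of $J_i$.
But, as for the elliptic $K$-curves of \cite{Elkies}, the obstruction is abelian of bounded exponent.

\begin{prop}\label{field}
\begin{enumerate}
\item The conjugates of $J_i$ under $G_{F_1}$ are isogenous to $J_i$.
\item The $J_i$ have semistable models over a finite extension $F_2$ of $F_1$ whose local degrees are bounded.
\item There are fixed $a,b$ with the following property.
If $M$ is semistable at a place $\lambda$ of $F_1$, and all $J_i$ have good reduction above $\lambda$, then $M$ has good reduction at $\lambda$, and $\lambda$ is $(a,b)$-pure for $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi$ be the tensor functor from representations of $\tG$ to motives over $\Qb$, and $Z$ the kernel of $\tG\to G$.
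For $\sigma\in G_{F_1}$, the $F_1$-structure gives an isomorphism $\sigma\xi\cong\xi$ on representations of $G$.
Let $X_\sigma$ be the $\bQ$-scheme of its extensions to tensor isomorphisms $\sigma\xi\cong\xi$.

We claim that $X_\sigma$ is nonempty, and so a $Z$-torsor.
With coefficients in $\Qb$, the given isomorphism extends to an isomorphism of the Betti fiber functors, since $\tG\to G$ is surjective.
Then $\xi$ and $\sigma\xi$ become two homomorphisms from the Tannakian group of motives over $\Qb$ to $\tG$, which agree modulo $Z$.
That group is connected, so they are equal.
This proves the claim, and (1) follows.

The map $\sigma\mapsto[X_\sigma]$ is a continuous homomorphism $G_{F_1}\to H^1(\bQ,Z)$.
It cuts out an abelian extension $F'$ of $F_1$ of exponent dividing $m$.
By local class field theory, $F'$ has bounded local degrees.

For $\sigma\in G_{F'}$, choose $\phi\in X_\sigma(\bQ)$.
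Composing $\phi$ with the map induced by $\sigma$ on $p$-adic realizations gives an element $g_p\in\tG(\bQ_p)$ which lifts $\rho_p(\sigma)$.
By $(\ast)$, $g_p$ preserves our lattices.
So $\phi$ gives an isomorphism between $\sigma A'_i$ and $A_i'$.
It respects polarizations, because it is a tensor isomorphism and $\bQ(-1)$ is a representation of $G$.
Hence the moduli point of $J_i$ is $F'$-rational.
Adding level $15$ structures, we get semistable models over an extension $F_2$ of $F'$ of bounded degree.
This proves (2).

In (3), $M$ is generated over some finite extension by abelian varieties with good reduction above $\lambda$, up to the finite kernel of $\tG\to\MT(C\times\prod J_i)$.
So its monodromy operators at $\lambda$ vanish.
As $M$ is semistable, it has good reduction.

By (2), $\sigma=\Frob_\lambda^f$ lies in $G_{F_2}$ for a fixed $f$.
It acts on $H^1(J_i)_p$ as $g_p$ times an automorphism of the polarized variety $J_i$.
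This automorphism has bounded order and commutes with $g_p$.
So, up to roots of unity of bounded order, the eigenvalues of $g_p$ on $V_i$ are among the eigenvalues of $\sigma$ on $H^1(J_i)_p$.
The latter are Weil numbers of bounded degree, independent of $p$.

Every root of $\tG$ is a difference of two weights of some $V_i$.
By Lemma~\ref{weights}, the eigenvalues of $\Frob_\lambda^{fm}$ on $M_p$ are therefore monomials, with bounded exponents, in these Weil numbers, those of $C$, and roots of unity of bounded order.
Take $a=fm$, and let $\Omega_\lambda$ consist of all such monomials of absolute value $N\lambda^{aw/2}$.
\end{proof}

\section{Finiteness}

\subsection{Comparison with the Faltings height}
In this subsection $\Sigma$ is empty.
Let $N$ be the product of the primes above which some $J_i$ has bad reduction.
By Proposition~\ref{field}, $M$ has good reduction away from $N$.

\begin{thm}\label{comparison}
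There are positive rational numbers $\gamma_i$, in a fixed finite set, such that every stable lattice $T$ satisfies
\[
h(M,T)=\sum_i\gamma_i\,h_\Fal(J_i)+O\bigl(\log(2+\log N)\bigr).
\]
\end{thm}

\begin{proof}
Let $\kappa_i$ be the Killing form of $\fg_i$, extended by zero to $\Lie\tG$.
On the center, the trace form of $M^\flat$ is $m^2$ times that of $M$, and it vanishes on the $\fg_i$.
The same holds for $V_i^\flat$.
As $\fg_i$ is simple over $\bQ$, we get
\[
B_M-m^{-2}B_{M^\flat}=\sum_i\alpha_i\kappa_i,\qquad
B_{V_i}-m^{-2}B_{V_i^\flat}=\beta_i\kappa_i .
\]
Here $\alpha_i,\beta_i$ are positive rational numbers.
They lie in a fixed finite set, since all dimensions are bounded.
Eliminating the $\kappa_i$ gives a relation $\sum a_jB_j=0$.
The combination $4\,\bQ(-1)-\bQ(-2)$ has trace form zero and $\sum a_jd_j=2$.
By adding a multiple of it, we arrange $\sum a_jd_j=0$.

We apply Theorem~\ref{linearity} over a finite extension of $F_1$ over which the sum of all our motives is defined, connected and semistable.
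The condition on the Galois image holds by $(\ast)$.
The representations of $S$ in the relation form a fixed finite set of motives over $F_1$, generated by $C$, and their lattices are $G_{F_1}$-stable.
So their heights are bounded, by Proposition~\ref{bounded}.
With $\gamma_i=\alpha_i/(8\nu\beta_i)$, we obtain
\[
\nu^{-1}h(M^{\oplus\nu},\Lambda)=\sum_i\gamma_i\,h_\Fal(J_i)+O(1).
\]

The two smallest primes not dividing $N$ are $O(2+\log N)$.
By Proposition~\ref{field}, the places of $F_1$ above them are $(a,b)$-pure.
We conclude by applying Proposition~\ref{bounded}, over $F_1$, to the lattices $\Lambda$ and $T^{\oplus\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}(1)]
A semistable principally polarized abelian variety $J$ over a number field $F_2$ satisfies
\[
h_\Fal(J)\geq\frac{c}{[F_2:\bQ]}\sum_{v'\ \mathrm{bad}}\log Nv'-c',
\]
where $c>0$ and $c'$ depend only on $\dim J$ \cite[Proposition 3.2]{Pazuki}.
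By Proposition~\ref{field}(1), if $J_i$ has bad reduction at one place above a place $v$ of $F_1$, it has bad reduction at all of them.
Their ramification indices are bounded.
So their contribution to the right hand side is at least a fixed positive multiple of $\log Nv$.

Hence $\sum\gamma_ih_\Fal(J_i)\geq c''\log N-O(1)$ for a fixed $c''>0$.
Theorem~\ref{comparison} now gives $h(M,T)\geq\frac12c''\log N-O(1)$.
Finally, the sum of $\log Nv$ over the bad places of $M$ is at most $[F:\bQ]\log N$.
\end{proof}

\subsection{The Shafarevich conjecture}

\begin{proof}[Proof of Theorem~\ref{two}(2)]
Fix a prime $p$, and let $\lambda$ be a place of $F_1$ not above $\Sigma$ or $p$.
An open subgroup of inertia at $\lambda$ acts on $V_{i,p}$ unipotently, through the finite kernel of $\tG\to G$.
So it acts trivially, and the $J_i$ have good reduction above $\lambda$.
By Proposition~\ref{field}, $\lambda$ is $(a,b)$-pure.

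Numbers of bounded degree and height are finite in number.
So the trace of $\Frob_\lambda$ on $M_p$ takes finitely many values as $M$ varies.
By Faltings' lemma \cite[proof of Satz 5]{Faltings83}, the traces at a fixed finite set of such places determine the semisimple representation $M_p$.
We may therefore fix the isomorphism class of $M_p$ as a representation of $G_{F_1}$.

Let $\fh$ be the Lie algebra of the Galois image on $M_p\oplus H^1(C)_p$; it is now fixed.
It is contained in $\Lie G\otimes\bQ_p=\Lie\tG\otimes\bQ_p$.
Put $A=\prod A_i$.
The action of a small open subgroup of $G_{F_1}$ on $H^1(A)_p$ is the exponential of the action of $\fh$, which is semisimple.
Every root of $\tG$ is a difference of two weights of $M$.
So, by Lemma~\ref{weights}, the weights of a Cartan subalgebra of $\fh$ on $H^1(A)_p$ lie in a fixed finite set.
There are thus finitely many possibilities for this $\fh$-module.
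By Faltings' isogeny theorem, $A$ lies in finitely many isogeny classes over $\Qb$.

Fix one of them.
Then $M_B$ is a semisimple representation of the fixed Lie algebra $\Lie\tG=\Lie\MT(A\times C)$, and this determines its Hodge structure.
By Lemma~\ref{weights} there are finitely many such representations.
So there are finitely many possibilities for $M$ over $\Qb$.

Suppose finally that $M$ and $M'$ become isomorphic over $\Qb$.
Then $\Hom(M_{\Qb},M'_{\Qb})$ is an Artin representation over $\bQ$ of dimension at most $n^2$, unramified outside $\Sigma$.
By the theorems of Minkowski and Hermite, it is trivial over a fixed finite extension $F'$ of $F$.
So $M'$ is a direct summand of the tensor product of $M$ with the Artin motive of $F'$.
There are finitely many of these up to isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{two}(1), the motives in question have good reduction outside a finite set of places which depends only on $F$, the Hodge numbers and $c$.
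Apply Theorem~\ref{two}(2).
\end{proof}

\section{Relationship with the Mumford-Tate Conjecture}

\subsection{Lattices in a fixed motive}

\begin{prop}\label{JZ}
Suppose that, over $\Qb$, $M$ belongs to the tensor category generated by an abelian variety $A$ which satisfies the Mumford-Tate conjecture.
Then the $\bZ$-motives $(M,T)$ over $F$ form finitely many isomorphism classes.
\end{prop}

\begin{proof}
Put $H=\MT(A)$.
Take a finite Galois extension $F'$ of $F$ over which $A$ is defined and connected, and $M$ is given by a representation of $H$.
By \cite[Theorem A]{CM}, the image of $G_{F'}$ in $H(\bZ_p)$ has index bounded independently of $p$.

Let $D\subset\End(M_B)$ be the semisimple algebra spanned by $H(\bQ)$, and $D_\bZ$ an order in it.
The $\bZ_p$-span of $G_{F'}$ is an order in $D\otimes\bQ_p$.
For large $p$ it is contained in $D_\bZ\otimes\bZ_p$, and we claim equality.
Otherwise, some nonzero linear form on $D_\bZ/p$ vanishes on a subgroup of $H(\bF_p)$ of bounded index.
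But for large $p$ such a form is a nonzero function of bounded degree on the connected group $H_{\bF_p}$, so it has only $O(p^{\dim H-1})$ zeros.

Hence the $G_{F'}$-stable lattices are the lattices stable under one order of $D$.
By the Jordan-Zassenhaus theorem, they give finitely many $\bZ$-motives over $F'$.
Each of these has finitely many forms over $F$, because $H^1$ of a finite group with values in an arithmetic group is finite \cite{BS}.
\end{proof}

\begin{cor}\label{HK}
Among the $\bZ$-motives of Theorem~\ref{main}, those satisfying the hypothesis of Proposition~\ref{JZ} form finitely many isomorphism classes.
In particular, Kato's conjecture holds for the motives $H^2(X,\bZ)$, where $X$ runs through all K3 surfaces and hyperk\"ahler varieties over $F$ with given $b_2\geq4$, of any dimension, deformation type and degree.
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} and Proposition~\ref{JZ}.
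By \cite{Andre}, $H^2(X)$ is generated over $\Qb$ by the Kuga-Satake variety $A$, and it satisfies the Mumford-Tate conjecture.
So does $A$, since $\MT(A)\to\MT(H^2(X))$ is an isogeny.
\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem~\ref{equivalence}]
By Corollary~\ref{HK}, (2) implies (1).
The converse is the argument of Tate and Zarhin, as used in \cite[4.4]{Kato1} and \cite[Section 10]{Kos}.

Let $A$ be an abelian variety, which we may assume semistable and connected over $F$.
Put $N=H^1(A)^{\otimes r}$ and $M=N\oplus N$, and take a stable lattice $T$.
Let $U\subset M_p$ be the graph of some $f\in\End_{G_F}(N_p)$.
Define $T^{(k)}$ by replacing $T_p$ with $(U\cap T_p)+p^kT_p$.
These lattices have bounded heights, by Proposition~\ref{bounded}.
By (1), infinitely many are isomorphic to a single $T^{(k_0)}$.
A $p$-adic limit of the isomorphisms is an element of $\End(M)\otimes\bQ_p$ with image $U$.
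So $\MT(A)$ preserves $U$, that is, it commutes with $f$.

Thus $\MT(A)_{\bQ_p}$ and the Zariski closure of the Galois image have the same commutant on every tensor power of $H^1(A)_p$.
Both groups are reductive \cite{Faltings83} and contain the scalars \cite{Bogomolov}.
Hence they are equal.
\end{proof}

\begin{rem}
The field $F$ has been fixed throughout, and this is what fixes the torus $S$.
For the variant of the conjecture in which $F$ runs through fields of bounded degree, our method would need control of the heights of the CM motives $M^\flat$ and $V_i^\flat$ as $S$ varies.
We do not obtain that variant, nor any case of the conjecture for motives which are not abelian.
\end{rem}

\end{document}
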